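\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{A level-set mean curvature flow with an arbitrary boundary:\\
boundary regularity and well-posedness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a level-set mean curvature flow for oriented hypersurfaces in $\R^n$ that span a fixed closed submanifold $\Sigma$ of codimension two. No convexity is assumed. The level-set function is circle valued and winds once around $\Sigma$. Almost every level set is a non-fattening Brakke flow with boundary $\Sigma$. It is smooth up to the boundary outside a closed subset of $\Sigma\times(0,\infty)$ of locally finite $(n-2)$-dimensional measure, and this bound is sharp. In $\R^3$, almost every level set is smooth along the whole of $\Sigma$ at almost every time. We deduce a comparison principle, which makes the level-set Dirichlet problem well posed in $\R^2$ and $\R^3$.
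\end{abstract}

\section{Introduction}\label{S1}

For a closed hypersurface, the level-set method of \cite{CGG,ES1} produces a unique global evolution by mean curvature. For generic initial data this evolution does not fatten and is a Brakke flow \cite{ES4,I}. In this paper we look for the same picture when the hypersurface has a fixed boundary, and we ask how smoothly that boundary is attained.

Let $\Gamma_0\subset\R^n$, $n\ge2$, be a compact, oriented, smoothly embedded hypersurface with boundary $\Sigma$. We study the problem
\begin{equation}\label{EMCD}
V=H\ \text{ on }\Gamma_t,\qquad \partial\Gamma_t=\Sigma,\qquad \Gamma_t|_{t=0}=\Gamma_0,
\end{equation}
where $V$ is the normal velocity and $H$ is the sum of the principal curvatures.

Much is known when $\Sigma$ lies on the boundary of a strictly mean-convex domain containing $\Gamma_0$. In this case P.~Sternberg and W.~P.~Ziemer \cite{SZ} constructed a level-set flow. B.~White \cite{W3}, after earlier work of A.~Stone \cite{St}, proved that the flow is smooth at $\Sigma$ for all positive times.

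Without such a barrier the interior of $\Gamma_t$ may run into $\Sigma$. Global Brakke flows still exist \cite{W3,ST}. X.~Bian, Y.~Giga and H.~Mitake \cite{BGM} obtained a global level-set flow by treating $\Sigma$ as an obstacle; see also \cite{W1}, and \cite{LT} for generic level sets in obstacle problems. Their flow contains every evolution that moves by mean curvature away from $\Sigma$, including a self-intersecting one that passes through $\Sigma$.

On the regularity side there are $\eps$-regularity theorems \cite{W2,Ga}. White \cite{W4} showed that M\"obius strips can develop boundary singularities, whereas an oriented shrinker with linear boundary and a small singular set is a half-plane. Oriented area-minimizing hypersurfaces are regular along any smooth boundary, by R.~Hardt and L.~Simon \cite{HS}. For the flow with a general boundary, we know of no earlier bound on the size of the boundary singular set.

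We describe $\Gamma_t$ by a circle-valued function, all of whose level sets span $\Sigma$. Such functions were used for spirals by T.~Ohtsuka \cite{O}, who removes a disk around each center and imposes a right-angle condition there. For a curve attached to a point, N.~Forcadel, C.~Imbert and R.~Monneau \cite{FIM} treated polar graphs with a driving force. They left the comparison principle for the level-set equation open.

Let $N$ be the manifold with boundary obtained from $\R^n$ by replacing each $z\in\Sigma$ with the circle of unit normals at $z$. Near $\partial N$ we use polar coordinates $(z,r,\theta)$, where $z$ is the nearest point of $\Sigma$ and $r=\dist(\cdot,\Sigma)$. We solve
\begin{equation}\label{Elev}
u_t=\Delta_1u:=|\nabla u|\Div\frac{\nabla u}{|\nabla u|}\qquad\text{in }(\R^n\setminus\Sigma)\times(0,\infty)
\end{equation}
for a function $u$ on $N\times[0,\infty)$ with values in $\R/2\pi\Z$.

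A smooth function $u_0:N\to\R/2\pi\Z$ is \emph{well prepared} if it is constant outside a ball, maps each circle in $\partial N$ diffeomorphically onto $\R/2\pi\Z$, and satisfies
\begin{equation}\label{Eprep}
\sup_{0<\eps\le1}\Big(\sup\Big|W_0\Div\frac{\nabla u_0}{W_0}\Big|
+\int\Big|\Div\frac{\nabla u_0}{W_0}\Big|\,dx\Big)<\infty,
\qquad W_0=\sqrt{\eps^2+|\nabla u_0|^2}.
\end{equation}
We orient $\theta$ so that $\partial_\theta u_0>0$ on $\partial N$. These conditions do not restrict $\Gamma_0$. After an arbitrarily short classical evolution, it is a regular level set of such a function (Lemma \ref{Lfan}).

Let $\Gamma^s_t\subset\R^n$ be the image of $\{u(\cdot,t)=s\}$. We say that the level $s$ is \emph{classical} at $(z_0,t_0)\in\Sigma\times(0,\infty)$ if, over a space-time neighborhood of this point, $\{u=s\}$ is a single graph $\theta=\gamma(z,r,t)$ that is smooth up to $r=0$ and moves by mean curvature. Then $\Gamma_t^s$ solves \eqref{EMCD} there in the usual sense. Let $S^s$ be the closed subset of $\Sigma\times(0,\infty)$ where the level $s$ is not classical, and let $S^s_t\subset\Sigma$ be its slice at time $t$.

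\begin{thm}\label{Tmain}
Let $n\ge2$ and let $u_0$ be well prepared. There is a continuous function $u$ on $N\times[0,\infty)$, constant outside a fixed ball, which is a viscosity solution of \eqref{Elev} with $u(\cdot,0)=u_0$. It satisfies $u_\theta\ge0$ on $\partial N$ and $|u_t|\le C$. For every $T>0$, near $\partial N$ and for $t\le T$,
\begin{equation}\label{Eest}
|\nabla_zu|+|u_\theta|+r^{4/5}|u_r|\le C_T.
\end{equation}
For almost every $s$ the following statements hold.
\begin{itemize}
\item[{\rm(i)}] No $\Gamma^s_t$ has an interior point. The set $\bigcup_t\Gamma^s_t\times\{t\}$ is the support of a standard Brakke flow with boundary $\Sigma$, in the sense of \cite{W3}. This flow starts from $\Gamma^s_0$ and has multiplicity one for almost every $t$. Its singular points on $\Sigma$ are exactly the points of $S^s$.
\item[{\rm(ii)}] $\cH^{n-2}\big(S^s\cap\{t\le T\}\big)<\infty$ for every $T>0$.
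\item[{\rm(iii)}] If $n\ge3$, then $\cH^{n-3}(S^s_t)=0$ for almost every $t$.
\end{itemize}
\end{thm}

Hausdorff measures are Euclidean, so $\Sigma\times(0,\infty)$ has dimension $n-1$. In every dimension the measure in (ii) can be positive for a whole interval of levels; see Example \ref{Xsharp}.

\begin{cor}\label{Cgen}
Every compact, oriented, smoothly embedded hypersurface with boundary $\Sigma$ is a $C^\infty$ limit of hypersurfaces with the same boundary, each of which starts a standard Brakke flow whose singular set on $\Sigma$ satisfies {\rm(ii)} and {\rm(iii)}. In $\R^3$ these flows are smooth and embedded near all of $\Sigma$, outside a closed set of times of measure zero.
\end{cor}

The last property is strong enough to serve as a boundary condition. We call a continuous function $u:N\times[0,\infty)\to\R/2\pi\Z$ a \emph{Dirichlet solution} if it is constant outside a ball, is uniformly Lipschitz in $t$, solves \eqref{Elev} in the viscosity sense, and
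\begin{equation}\label{Ebc}
S^s_t=\emptyset\quad\text{for almost every }(s,t).
\end{equation}

\begin{thm}\label{Twp}
Let $n=2$ or $3$. Every well-prepared $u_0$ is the initial value of exactly one Dirichlet solution $u$. If $v$ is another such solution and $u-v$ lifts to a real function, then $\max|u-v|(\cdot,t)$ is nonincreasing. If $s$ is a regular value of $u_0$, then $\Gamma^s_t$ depends only on the oriented hypersurface $\Gamma^s_0$.
\end{thm}

\begin{thm}\label{Tcons}
Let $n\ge2$, let $u$ be as in Theorem {\rm\ref{Tmain}}, and let $s$ be a regular value of $u_0$. If the classical solution $\Gamma_t$ of \eqref{EMCD} starting from $\Gamma^s_0$ exists and is embedded for $0\le t\le T$, then $\Gamma^s_t=\Gamma_t$ for $0\le t\le T$.
\end{thm}

Thus every Seifert surface of every link in $\R^3$ has a canonical global evolution, and generically this evolution does not fatten. We do not prove uniqueness for $n\ge4$, and we do not study singularities away from $\Sigma$.

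Let us outline the proofs. As in \cite{ES1}, we regularize \eqref{Elev} by letting the graph of $u/\eps$ move by mean curvature. In our setting this graph resembles half of a helicoid and has boundary $\Sigma\times\R$. The main step is the estimate \eqref{Eest}, uniformly in $\eps$. It gives $u$ a Lipschitz trace on $\partial N$ that is monotone in $\theta$. By White's wedge theorem, a generic level $s$ is singular at $(z,t)$ only if the trace equals $s$ on an arc of length at least $\pi$. The coarea formula then gives (ii). A balance of forces along $\Sigma$ shows that the height of such an arc has zero derivative in $z$ almost everywhere, and this gives (iii). For uniqueness, we compare two solutions only at those levels and times where one of them is classical along $\Sigma$. Lipschitz continuity in time takes care of the rest.

Section \ref{S2} collects the tools. Section \ref{S3} contains the estimates and global existence for the regularized problem. Theorem \ref{Tmain} and Corollary \ref{Cgen} are proved in Section \ref{S4}, and Theorems \ref{Twp} and \ref{Tcons} in Section \ref{S5}. Section \ref{S6} lists some open questions.

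\section{Basic properties of flows with boundary}\label{S2}

\subsection{Circle-valued level-set functions}

Let $u_0$ be well prepared and constant outside $B_R$, with $\Sigma\subset B_R$. To work on a compact space, we regard $B_R$ as a subset of the flat torus $\T^n$ of side $10R$, and we build $N$ from $\T^n$. We measure $\theta$ from the direction in which $u_0=0$. Set
\[
\tN=\{(x,a)\in N\times\R\mid u_0(x)=a\bmod 2\pi\}.
\]
Over a small tube $\{r\le2r_0\}$ this cover is $\Sigma\times[0,2r_0]\times\R$, with deck transformation $\theta\mapsto\theta+2\pi$. A continuous $u$ with initial value $u_0$ lifts to a real function on $\tN\times[0,\infty)$, again denoted by $u$, which increases by $2\pi$ under the deck transformation. The set $\{u=s\}$ in $\tN$ projects bijectively onto the corresponding level set in $N$.

If $u$ is nondecreasing in $\theta$ on $\partial\tN$, then
\[
I^s(z,t):=\{\theta\in\R\mid u(z,0,\theta,t)=s\}
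\]
is a compact interval of length less than $2\pi$. By continuity,
\begin{equation}\label{Esector}
\dist\big(\theta,I^s(z,t)\big)\to0\quad\text{if}\quad (z',r,t')\to(z,0,t)\ \text{ and }\ u(z',r,\theta,t')\to s.
\end{equation}

A \emph{fan} is a smooth family $\Gamma^s$, $|s|<s_0$, of compact, oriented, embedded hypersurfaces with boundary $\Sigma$, whose normal variation in $s$ is positive off $\Sigma$ and has nonzero conormal derivative on $\Sigma$. Every $\Gamma_0$ is the central leaf of a fan of normal graphs. If the leaves move by \eqref{EMCD} for a short time, they still form a fan, by the strong maximum principle and Hopf's lemma. They then also satisfy $H=0$ on $\Sigma$.

\begin{lemma}\label{Lfan}
If the leaves of a fan satisfy $H=0$ on $\Sigma$, then there is a well-prepared $u_0$ whose level set $\{u_0=s\}$ is regular and equal to $\Gamma^s$ for small $|s|$.
\end{lemma}

\begin{proof}
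The leaves with $|s|\le s_1$ foliate a band in $N$, and each circle of $\partial N$ crosses this band once, transversally. Put $u_0=s$ on the band. A graph $\theta=\gamma(z,r)$ has mean curvature $2\gamma_r+\vec H_\Sigma\cdot e_\theta$ at $r=0$. So the condition $H=0$ on $\Sigma$ for the level sets of $u_0$ is the linear relation
\[
2\partial_ru_0=(\vec H_\Sigma\cdot e_\theta)\,\partial_\theta u_0\quad\text{on }\partial N.
\]
With a partition of unity, extend $u_0$ outside the band with values in $(s_1,2\pi-s_1)$, keeping this relation and $\partial_\theta u_0>0$ on $\partial N$. We may arrange that $u_0$ is a Morse function in a large ball $B_R$, equals $\pi+e^{-1/(R-|x|)}$ just inside $\partial B_R$, and equals $\pi$ outside.

It remains to check \eqref{Eprep}. Near $\Sigma$ the level sets have mean curvature $O(r)$, the gradient is comparable to $1/r$, and $|\nabla^2u_0|\le C/r^2$. Hence
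\[
\big|W_0\Div(\nabla u_0/W_0)\big|\le|\Delta_1u_0|+|\nabla^2u_0|/|\nabla u_0|^2\le C.
\]
Away from $\Sigma$ the left side is at most $C|\nabla^2u_0|$. So the integrand in \eqref{Eprep} is at most $C/|\nabla u_0|$, which is locally integrable in $B_R$. Near $\partial B_R$ the field $\nabla u_0/W_0$ is radial, with a bounded monotone profile, so its divergence is bounded in $L^1$.
\end{proof}

\subsection{Weak set flows}

A closed set $K$ in space-time is a \emph{weak set flow} if its characteristic function is a viscosity subsolution of \eqref{Elev}. This is a local property, and in $\tN$ we require it only where $r>0$. Examples are the sets $\{u\ge a\}$ and $\{u\le a\}$ for a viscosity solution $u$, and closed regions bounded by classical flows; see \cite{G,I}. We use two facts.

\begin{itemize}
\item[(A1)] If the restriction of a $C^{2,1}$ function $G$ to $K\cap\{t\le t_0\}$ has a local maximum at $(x_0,t_0)$, and $\nabla G\ne0$ there, then $G_t\ge\Delta_1G$ there.
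\item[(A2)] If two weak set flows are disjoint in an open ball for $t_1\le t<t_0$, then they are disjoint in this ball at time $t_0$.
\end{itemize}

The first follows from the definition. The second is Ilmanen's localized avoidance principle \cite[Appendix C]{CCMS}. It is stated there for flows in $\R^n$. A flow in a ball is extended to $\R^n$ by adding the complement of the ball, which is a static weak set flow.

\subsection{Brakke flows with boundary}

We follow \cite{W3}. For a Brakke flow $\mu_t$ with boundary $\Sigma$, almost every $\mu_t$ is an integral varifold with
\[
\int\Div_{\mu_t}X\,d\mu_t=-\int\vec H\cdot X\,d\mu_t+\int_\Sigma\eta\cdot X,\qquad|\eta|\le1.
\]
Moreover, $\vec H$ is locally square integrable in space-time, and Brakke's inequality holds. We call $\eta$ the conormal. The flow is \emph{standard} if its mod $2$ boundary is $\Sigma$ for almost every $t$, and if it is smooth near each point where a tangent flow is a plane or half-plane of multiplicity one. Smooth embedded flows are standard. We need the following results.

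\begin{itemize}
\item[(B1)] Standard flows with locally bounded mass and smoothly converging boundaries have locally bounded $\iint|\vec H|^2$. A subsequence converges, at every time, to a standard flow \cite{W3}.
\item[(B2)] If varifolds as above converge as measures, their boundaries converge smoothly, and $\int|\vec H|^2$ is locally bounded, then the conormals converge weakly \cite[\S4]{W3}.
\item[(B3)] Tangent flows exist at boundary points. For $t<0$ they have the form $\sqrt{-t}\,\mu$, where $\mu$ is an integral varifold of polynomial mass growth with $\vec H=-x^\perp/2$. If a tangent flow of a standard flow lies in a wedge of opening less than $\pi$ whose edge is tangent to the boundary, then the point is regular \cite[Theorem 1.2]{W3}.
\item[(B4)] Suppose that a flow is smooth for $t<T$, and that a tangent flow at a boundary point at time $T$ is a half-plane of multiplicity one. Then, near this point, the flow is smooth and embedded up to time $T$ \cite{W2}.
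\end{itemize}

The next lemma uses the angle function in the manner of \cite[\S11]{HS}; compare \cite{W4}.

\begin{lemma}\label{Lflat}
Let $P\subset\R^k$ be a linear subspace of codimension two, with polar coordinates $(r,\theta)$ around it. Let $\mu$ be an integral $(k-1)$-varifold of polynomial mass growth with $\vec H=-x^\perp/2$ in $\R^k\setminus P$. If $\mu$ is supported in a sector $\{\alpha\le\theta\le\beta\}$ with $\beta-\alpha<2\pi$, then it is a finite sum of half-planes bounded by $P$.
\end{lemma}

\begin{proof}
We have $\int(\Div_\mu X-\frac12x\cdot X)e^{-|x|^2/4}\,d\mu=0$ for $X$ compactly supported off $P$. Take $X=\theta\,re_\theta$. A cutoff at distance $\delta$ from $P$ causes an error that tends to zero with $\delta$, because $|X|\le Cr$ and $\mu(P)=0$. Since $re_\theta$ is a Killing field orthogonal to $x$, we get
\[
\int|e_\theta^\top|^2e^{-|x|^2/4}\,d\mu=0.
\]
Thus the normal is $\pm e_\theta$ almost everywhere. It follows that $\vec H=0$, and that $\zeta(\theta)\mu$ is stationary off $P$ for every smooth $\zeta\ge0$.

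Let $x\notin P$ be in the support of $\mu$. If $\zeta=1$ near $\theta(x)$, the monotonicity formula gives $\int_{B_{r(x)/2}(x)}\zeta\,d\mu\ge c\,r(x)^{k-1}$. Let $\zeta$ decrease to the characteristic function of $\{\theta(x)\}$. We find that the restriction of $\mu$ to the half-plane through $x$ is nonzero and stationary off $P$. By the constancy theorem it is a positive integer multiple of this half-plane. The mass bound allows only finitely many of them.
\end{proof}

\section{Estimates for approximate solutions}\label{S3}

\subsection{Helicoidal graphs}

For $0<\eps\le1$ we consider
\begin{equation}\label{Eeps}
u_t=W\Div\frac{\nabla u}{W},\qquad W=\sqrt{\eps^2+|\nabla u|^2},\qquad u(\cdot,0)=u_0.
\end{equation}
In this section we write $u$ for the solution $u^\eps$. The equation says that
\[
M_t=\text{closure of }\{(x,y)\in(\T^n\setminus\Sigma)\times\R\mid u(x,t)=\eps y\bmod2\pi\}
\]
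moves by mean curvature.

If $u(\cdot,t)$ is smooth on $N$ and $u_\theta>0$ on $\partial N$, we can solve $u=\eps y$ for $\theta$ near $r=0$. So $M_t$ is a smooth embedded hypersurface with boundary $\Sigma\times\R$, and it is compact modulo the period $2\pi/\eps$ in $y$. We call it a \emph{helicoidal graph}. A $C^2$-small smooth perturbation with the same boundary and period is again helicoidal, since its lift to $N\times\R$ changes little in $C^1$.

By \eqref{Eprep}, $M_0$ has $H=0$ on its boundary. Hence the flow with fixed boundary exists for a short time, is $C^{2,1}$ up to $t=0$, and is smooth for $t>0$. Let $[0,T_\eps)$ be the maximal interval on which it exists and is helicoidal.

On $M_t$ we set
\[
\nu=\frac{(\nabla u,-\eps)}{W},\qquad\varphi=\frac1W=-\frac{\nu_y}{\eps},\qquad\cL=\partial_t-\Delta_{M_t}.
\]
In computations on $M_t$ we write $\nabla$ for the tangential derivative, $D$ for the ambient derivative, and $A$ for the second fundamental form. We have $|H|=|u_t|\varphi$. Each of $\nu$, $\varphi$ and $H$ solves $\cL\psi=|A|^2\psi$, and $\varphi=H=0$ on the boundary. For a fixed ambient function $h$ and vector field $X$,
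\begin{equation}\label{Eamb}
\cL h=-\tr_{M}D^2h,\qquad
(\cL-|A|^2)(\nu\cdot X)=-2A_{ij}\,\tau_j\cdot D_{\tau_i}X-\nu\cdot\tr_MD^2X.
\end{equation}
Here $\tau_i$ is an orthonormal tangent frame and $\nabla_i\nu=A_{ij}\tau_j$.

In the tube, let $\Pi$ and $\Pi^\perp$ be the orthogonal projections of $\R^{n+1}$ onto $T_z\Sigma$ and onto the normal plane of $\Sigma$ in $\R^n$. Then
\[
D^2r=\frac{e_\theta\otimes e_\theta}{r}+O(1),\qquad D^2\frac{r^2}{2}=\Pi^\perp+O(r).
\]
Since $M_t$ is a hypersurface, $\tr_M\Pi^\perp\ge1$. For small $r$ it follows that
\begin{equation}\label{Er}
\cL r\le C,\qquad\cL r^2\le-1,\qquad\cL r^{3/2}\le-\tfrac34r^{-1/2}+C.
\end{equation}

\subsection{Estimates up to the boundary}

In this subsection we fix $T>0$ and consider $t<\min(T,T_\eps)$. Constants may depend on $u_0$, $\Sigma$ and $T$, but not on $\eps$. We put $f=\Pi\nu$.

\begin{lemma}\label{Ltan}
We have $|H|\le C\varphi$ with $C$ independent of $T$. Moreover, $r\le C\varphi$ everywhere, and $|f|\le C\varphi$ for $r\le r_0$.
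\end{lemma}

\begin{proof}
The first inequality holds at $t=0$ by \eqref{Eprep}, and it holds on the boundary. The maximum principle preserves it.

For the other two we extend vector fields on $\Sigma$ so that they are Killing fields to first order. Given a tangent field $e$ on $\Sigma$, set
\[
X_e(z+\xi)=e(z)-\mathcal S_\xi e(z),\qquad \xi\perp T_z\Sigma,
\]
where $\mathcal S_\xi e\cdot\tau=\mathrm{II}_\Sigma(e,\tau)\cdot\xi$ for $\tau\in T_z\Sigma$. If the covariant derivative of $e$ vanishes at $z$, then $D_\tau X_e=\mathrm{II}_\Sigma(e,\tau)$ and $D_\xi X_e=-\mathcal S_\xi e$ at $z$. So $DX_e$ is antisymmetric at $z$, and its symmetric part is $O(r)$ on the normal disk through $z$. Since $A$ is symmetric, \eqref{Eamb} gives
\begin{equation}\label{Ekill}
\big|(\cL-|A|^2)(\nu\cdot X_e)\big|\le C(1+r|A|)
\end{equation}
at points over this disk.

Let $g=\max\{\nu\cdot X_e\mid e\in T_z\Sigma,\ |e|=1\}$, with $g=0$ if $n=2$. Then $g\ge|f|/2$ for small $r$, and $g=0$ on the boundary. At a given point, extend a maximizing vector $e$ by parallel transport along radial geodesics of $\Sigma$. The smooth function $\nu\cdot X_e$ touches $g$ from below at that point and satisfies \eqref{Ekill} there. The inequalities below refer to these support functions.

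Let $h$ be smooth and positive off $\Sigma$, with $h=r+\Lambda r^2$ for $r\le r_0$. Let $\chi(r)$ be a cutoff which equals $1$ for $r\le r_0$ and $0$ for $r\ge2r_0$. Put $F=\chi g+h$. For $r\le r_0$, \eqref{Er} and \eqref{Ekill} yield
\[
(\cL-|A|^2)F\le C+Cr|A|-\Lambda-r|A|^2\le0
\]
if $\Lambda$ is large. For $r\ge r_0$ the function $h$ is bounded below, so
\[
(\cL-|A|^2)F\le C(1+|A|)-h|A|^2\le CF.
\]
On the boundary $F=0$. At $t=0$ we have $F\le C\varphi$, because $u_0$ is smooth on $N$. The maximum principle now gives $F\le Ce^{Ct}\varphi$.
\end{proof}

Lemma \ref{Ltan} bounds $r|u_r|$, which is just short of continuity at $r=0$. The next lemma gains a power of $r$. Put $\omega=\nu\cdot rDr=ru_r\varphi$.

\begin{lemma}\label{Lrad}
For $r\le r_0$ we have $|\omega|^{4/5}\le C\varphi$.
\end{lemma}

\begin{proof}
By Lemma \ref{Ltan} we can choose $\varphi_1$ and $r_1$ so small that, on the closure of $\Omega=\{\varphi<\varphi_1,\ r<r_1\}$,
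\[
|f|+\varphi\le\tfrac12,\qquad\varphi^2+|f|^2\le\tfrac14\varphi,\qquad r^{3/2}\le\tfrac14\varphi.
\]
Outside $\Omega$ the function $\varphi$ is bounded below, and there is nothing to prove.

We first observe that
\begin{equation}\label{EA}
|A|\le C(1+|\nabla f|+|\nabla\varphi|)\qquad\text{in }\Omega.
\end{equation}
Indeed, let $e$ be a unit vector in $T_z\Sigma\oplus\R e_y$. Then $|\nu\cdot e|\le\frac12$, and
\[
|A(\tau_i,e^\top)|=|\nabla_i\nu\cdot e|\le|\nabla f|+|\nabla\varphi|+C.
\]
The vectors $e^\top$ have length at least $\frac12$ and span a hyperplane of the tangent space of $M_t$. This controls all entries of $A$ except one diagonal entry, and that one is controlled by $|H|\le C$.

For $0<\kappa\le1$ consider
\[
\Psi=G-\kappa|\omega|^{4/5},\qquad G=\varphi-\varphi^2-|f|^2-r^{3/2}\ge\tfrac12\varphi.
\]
By \eqref{Eamb}, $\cL f=|A|^2f+O(1+|A|)$. Using \eqref{Er} and \eqref{EA}, and decreasing $r_1$, we obtain
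\begin{align}
\cL G&\ge|A|^2(\varphi-2\varphi^2-2|f|^2)+2|\nabla\varphi|^2+2|\nabla f|^2+\tfrac34r^{-1/2}-C(1+|A|)\notag\\
&\ge c\,(|A|^2+r^{-1/2})\qquad\text{in }\Omega.\label{EG}
\end{align}

For small $\kappa$ we have $\Psi\ge0$ on the parabolic boundary of $\Omega$. In fact, $\Psi=0$ at $r=0$, and $\varphi$ is bounded below where $\varphi=\varphi_1$ or $r=r_1$. At $t=0$ we have $|\omega|\le Cr\varphi\le C\varphi^2$.

Suppose that $\Psi$ has a negative minimum on some compact time interval starting at $0$. At the minimum point, $\cL\Psi\le0$ and
\begin{equation}\label{Emin}
cr\le\varphi\le2|\omega|^{4/5}.
\end{equation}
The field $rDr$ is smooth, so $\cL\omega=|A|^2\omega+O(1+|A|)$. For a unit tangent vector $\tau$ we have $\nu\cdot\Pi^\perp\tau=-\nu\cdot(I-\Pi^\perp)\tau=O(\varphi)$ by Lemma \ref{Ltan}. Hence
\[
|\nabla\omega|\le r|A|+C\varphi\le C\varphi(1+|A|).
\]
By \eqref{Emin}, $|\omega|^{-1/5}\le Cr^{-1/4}$ and $|\omega|^{-6/5}\varphi^2\le C$. Therefore
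\[
\cL|\omega|^{4/5}\le|A|^2|\omega|^{4/5}+C|\omega|^{-1/5}(1+|A|)+|\omega|^{-6/5}|\nabla\omega|^2\le C(|A|^2+r^{-1/2}),
\]
with $C$ independent of $\kappa$. For small $\kappa$, this and \eqref{EG} give $\cL\Psi>0$, a contradiction. Thus $\kappa|\omega|^{4/5}\le G\le\varphi$ in $\Omega$.
\end{proof}

In terms of $u$, Lemma \ref{Ltan} says that $|u_t|$, $r|\nabla u|$ and $|\Pi\nabla u|$ are bounded. Lemma \ref{Lrad} gives
\[
r|u_r|=|\omega|/\varphi\le C|\omega|^{1/5}\le Cr^{1/5}.
\]
We have $\partial_\theta=re_\theta$, and the coordinate fields $\partial_{z_i}$ lie in $T_z\Sigma$ up to an error $O(r)$. So \eqref{Eest} holds for $u^\eps$, uniformly in $\eps$. In particular, the functions $u^\eps$ are uniformly H\"older continuous up to $\partial N$.

\subsection{Global existence}

\begin{prop}\label{Pglobal}
For every $\eps\in(0,1]$ we have $T_\eps=\infty$.
\end{prop}

\begin{proof}
Suppose that $T=T_\eps<\infty$. Then $u$ extends continuously to $N\times[0,T]$ and is nondecreasing in $\theta$ on $\partial N$. By the interior estimates of \cite{EH}, it is smooth up to time $T$ away from $\Sigma$.

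Fix $(z,y_0)\in\Sigma\times\R$ and put $[\alpha,\beta]=I^{\eps y_0}(z,T)$. Let $\mu$ be the slice at time $-1$ of a tangent flow at $(z,y_0,T)$. It is a limit of dilated slices $M^j$. By \eqref{Esector}, $\mu$ is supported in $\{\alpha\le\theta\le\beta\}$. By Lemma \ref{Lflat}, it is a finite sum of half-planes. We claim that there is exactly one, counted with multiplicity.

Let $Q=\{r>0,\ \alpha-\delta<\theta<\beta+\delta\}$, where $\beta-\alpha+2\delta<2\pi$. On compact subsets of $Q$ and for large $j$, the hypersurface $M^j$ is the boundary of the dilation $E^j$ of $\{u>\eps y\}$. Along a subsequence, $E^j\to E$ in $L^1_{\rm loc}(Q)$. The half-planes of $\mu$ divide $Q$ into sectors. The set $E$ is a union of some of these; it contains the last one and not the first.

The formula for $\nu$ defines a unit vector field off $\Sigma\times\R$, and its divergence is $u_t/W$. This is bounded by $C/\eps$, so it tends to zero under the dilations. Apply the divergence theorem to $\zeta\nu$ on $E^j$ and on its complement. In the limit we get
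\begin{equation}\label{Eflux}
\int\zeta\,d\mu\le\min\Big(\int_E|D\zeta|,\ \int_{Q\setminus E}|D\zeta|\Big)\qquad\text{for }0\le\zeta\in C^1_c(Q).
\end{equation}
By choosing $\zeta$ to vary slowly along the edge, we see that \eqref{Eflux} also holds in the two-dimensional cross-section, where $\mu$ is a sum of rays.

First let $\zeta$ approximate the characteristic function of a thin rectangle around a segment of one ray. Then \eqref{Eflux} shows that this ray has multiplicity one and has $E$ on exactly one side. So the number of rays is odd. If there were three or more, two consecutive rays would enclose an angle less than $\pi$. Take the triangle with two unit sides on these rays, enlarge it slightly across these sides, and remove a small disk at the vertex. Let $\zeta$ approximate its characteristic function. Then \eqref{Eflux} says that the third side has length at least $2$, which is false. This proves the claim.

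By (B4), the flow is smooth and embedded up to time $T$. Near the boundary, $M_T$ is a smooth graph $\theta=\gamma(z,r,y)$. The bound $\varphi\ge cr$ shows that $\gamma_y>0$ at $r=0$. Hence $M_T$ is helicoidal, and the flow continues beyond $T$. This is a contradiction.
\end{proof}

The last estimate is that of \cite{ES4}, adapted to our boundary.

\begin{lemma}\label{LL1}
The integral $\int|\Div(\nabla u/W)|\,dx$ is nonincreasing in $t$. It is therefore bounded independently of $\eps$ and $t$.
\end{lemma}

\begin{proof}
The function $k=\Div(\nabla u/W)=u_t/W$ has the sign of $u_t$. It satisfies $k_t=\Div(B\nabla u_t)$, where $B=W^{-1}(I-W^{-2}\nabla u\otimes\nabla u)\ge0$. For fixed $\eps$ and $t>0$, smoothness on $N$ implies that $k_t$ and $B\nabla u_t$ are bounded. So integration by parts produces no term on $\Sigma$. For smooth nondecreasing approximations $\sigma$ of the sign function,
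\[
\int\sigma(u_t)k_t\,dx=-\int\sigma'(u_t)\,B\nabla u_t\cdot\nabla u_t\,dx\le0.
\]
Integrate in time and pass to the limit. The bound then follows from \eqref{Eprep}.
\end{proof}

\section{Level sets versus Brakke flows}\label{S4}

Along a sequence $\eps\to0$, the functions $u^\eps$ converge uniformly on each $N\times[0,T]$ to a function $u$. It satisfies \eqref{Eest}, $|u_t|\le C$, $r|\nabla u|\le C_T$, and $u_\theta\ge0$ on $\partial N$. As in \cite{ES1}, it is a viscosity solution of \eqref{Elev}.

Let $c_0$ be the value of $u_0$ outside $B_R$, and choose $R'<R$ with $\Sigma\subset B_{R'}$. On $(\T^n\setminus B_{R'})\times[0,T]$ we compare $u$ with the static super- and subsolutions $c_0\pm\Lambda(R-|x|)_+$, where $\Lambda$ is large. This gives $u=c_0$ outside $B_R$. Thus $u$ is also a solution on $\R^n$. It remains to prove (i)--(iii) of Theorem \ref{Tmain}.

\subsection{Almost every level is a Brakke flow}

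This subsection follows the idea of \cite{ES4}. Since $W^\eps\le\eps+|\nabla u^\eps|^2/W^\eps$, we have
\[
\int W^\eps dx\le C\eps+\int|\nabla u|\,dx+\int\frac{\nabla u^\eps}{W^\eps}\cdot\nabla(u^\eps-u)\,dx.
\]
The difference $u^\eps-u$ is a real function that tends to zero uniformly. After integration by parts, the last term tends to zero by Lemma \ref{LL1}. Together with lower semicontinuity, this gives
\begin{equation}\label{Estrict}
\int W^\eps(x,t)\,dx\to\int|\nabla u(x,t)|\,dx\qquad\text{for every }t\ge0.
\end{equation}

Let $M^{\eps,s}_t=\{u^\eps=s+\eps y\bmod2\pi\}$, a vertical translate of $M_t$. Put
\[
m_\eps(s,t)=\int_{M^{\eps,s}_t}\rho(y)\,d\cH^n,\qquad\rho(y)=\frac1{\pi\cosh y}.
\]
Since $|\rho'|\le\rho$ and the boundary is fixed, $\partial_tm_\eps\le m_\eps/4$. Let $\mu^s_t$ be the perimeter measure of $\{u(\cdot,t)>s\}$ in the interior of $\tN$, projected to $\T^n$. Since $\int\rho=1$, Fubini's theorem and the coarea formula give
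\[
\int_0^{2\pi}m_\eps(s,t)\,ds=\int W^\eps dx,\qquad\int_0^{2\pi}\mu^s_t(\T^n)\,ds=\int|\nabla u|\,dx.
\]

For fixed $t$, the set $\Gamma^s_t$ is Lebesgue null for all but countably many $s$. For such $s$, the sets $\{u^\eps>s+\eps y\}$ converge in $L^1_{\rm loc}$ to $\{u>s\}\times\R$. Hence every weak limit of the area measures of $M^{\eps,s}_t$ is at least $\mu^s_t\times dy$, and $\liminf m_\eps(s,t)\ge\mu^s_t(\T^n)$. By \eqref{Estrict}, $m_\eps(\cdot,t)$ converges to $s\mapsto\mu^s_t(\T^n)$ in $L^1(0,2\pi)$. By dominated convergence, the same holds locally in $(s,t)$. After passing to a subsequence, almost every $s$ has the following properties.
\begin{itemize}
\item[(a)] For $t=0$ and for almost every $t>0$, the set $\Gamma^s_t$ is Lebesgue null and $m_\eps(s,t)\to\mu^s_t(\T^n)<\infty$.
\item[(b)] The number $s$ is a regular value of $u_0$.
\item[(c)] The number $s$ is not a local maximum or minimum value of $u$ on $\tN\times(0,\infty)$, boundary points included.
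\end{itemize}
For (c), recall that a function on a second countable space has only countably many local extreme values. We call such $s$ \emph{good}.

\begin{lemma}\label{LBrakke}
Let $s$ be good. After a change on a null set of positive times, $\mu^s_t$ is a standard Brakke flow with boundary $\Sigma$ starting from $\Gamma^s_0$. Its support is $\bigcup_t\Gamma^s_t\times\{t\}$, and no $\Gamma^s_t$ has an interior point.
\end{lemma}

\begin{proof}
By (a), $m_\eps(s,t)$ is bounded on bounded time intervals. By (B1), a subsequence of $M^{\eps,s}_t$ converges to a standard flow $\hat\mu_t$ with boundary $\Sigma\times\R$. For $t=0$ and for almost every $t$,
\[
\hat\mu_t\ge\mu^s_t\times dy\qquad\text{and}\qquad\int\rho\,d\hat\mu_t\le\mu^s_t(\T^n).
\]
So $\hat\mu_t=\mu^s_t\times dy$ at these times. A Brakke flow has left limits in time, and it differs from them at only countably many times. Replacing $\hat\mu_t$ by its left limit for $t>0$ preserves Brakke's inequality, the Gaussian densities and the regular points. It makes $\hat\mu_t$ a product with $dy$ at every time. The defining properties of a standard flow pass from a product to its cross-section; compare \cite[\S8]{I}.

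Suppose that $u(\cdot,t_1)=s$ on a ball. For each $\delta>0$ the weak set flows $\{u\ge s+\delta\}$ and $\{u\le s-\delta\}$ avoid a smaller ball as it shrinks by mean curvature. Hence $u=s$ on an open set of space-time, contrary to (c). So no $\Gamma^s_t$ has an interior point.

The support of the flow is contained in the level set. It contains $\Sigma$ at all times, because $\Sigma$ is the mod $2$ boundary. Suppose that a point of $\{u=s\}$ with $r,t>0$ has a neighborhood $B\times J$ that misses the support, where $B$ is a ball and $J$ an interval. For almost every $t\in J$, the set $\{u(\cdot,t)>s\}$ has no perimeter in $B$. By continuity, the closed sets
\[
J_\pm=\{t\in J\mid\pm(u(\cdot,t)-s)\ge0\text{ on }B\}
\]
cover $J$. By (c), neither is all of $J$. So both are nonempty, and they meet. At a common time $u=s$ on $B$, which we have just excluded.
\end{proof}

\subsection{The singular set on the boundary}

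\begin{lemma}\label{Ldich}
Let $s$ be good and let $(z,t)\in\Sigma\times(0,\infty)$. The following are equivalent:
\begin{itemize}
\item[{\rm(1)}] $I^s(z,t)$ has length less than $\pi$;
\item[{\rm(2)}] $(z,t)$ is a regular point of the Brakke flow $\mu^s$;
\item[{\rm(3)}] the level $s$ is classical at $(z,t)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{Esector}, every tangent flow at $(z,t)$ lies in the sector $\{\theta\in I^s(z,t)\}$. So (1) implies (2) by (B3).

Assume (2). By Lemma \ref{LBrakke}, the set $\{u=s,\ r>0\}$ is, over a neighborhood of $(z,t)$, a single graph $\theta=\gamma$ that is smooth up to $r=0$. Suppose that $u=s$ at a point of $\partial\tN$ over this neighborhood which is not on the graph. Near that point $u-s$ has no zero with $r>0$, and so it does not change sign. This contradicts (c). Thus (3) holds.

Finally, (3) implies that $I^s(z,t)$ is a single point.
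\end{proof}

\begin{lemma}\label{Ljump}
Let $s$ be good, let $t_0>0$, and let $I^s(z_0,t_0)=[\alpha,\beta]$ with $\alpha<\beta$. Suppose that the functions $u(\cdot,0,q,t_0)$ on $\Sigma$, for rational $q\in(\alpha,\beta)$, are all differentiable at $z_0$ with the same gradient $p$. Then $p=0$.
\end{lemma}

\begin{proof}
Take parabolic dilations of $\mu^s$ at $(z_0,t_0)$, by factors $\lambda_j\to\infty$, which converge to a tangent flow. By \eqref{Esector} and Lemma \ref{Lflat}, its slices at negative times are sums of half-planes bounded by $T_{z_0}\Sigma$. In particular, their conormal is a constant vector. By (B1) and Fatou's lemma, there are a time $\tau\in[-2,-1]$ and a subsequence along which (B2) applies to the dilated slices at time $\tau$. So their conormals $\eta_j$ converge weakly to a constant.

Assume that $p\ne0$, and put $t_j=t_0+\lambda_j^{-2}\tau$. Let $z_j\in\Sigma$ satisfy $\lambda_j(z_j-z_0)\to\zeta$ with $p\cdot\zeta>0$. Since $u$ is Lipschitz in time, for rational $q\in(\alpha,\beta)$ and large $j$ we have
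\[
u(z_j,0,q,t_j)=s+\lambda_j^{-1}p\cdot\zeta+o(\lambda_j^{-1})>s.
\]
For $q<\alpha$ and large $j$, continuity gives $u(z_j,0,q,t_j)<s$. So the intervals $I^s(z_j,t_j)$ converge to $\{\alpha\}$. By Lemma \ref{Ldich} the level is classical at $(z_j,t_j)$ for large $j$, and its conormal there tends to $-e_r(\alpha)$. Here $e_r(\theta)$ is the radial unit vector at $z_0$ with angle $\theta$.

Thus $\eta_j\to-e_r(\alpha)$ locally uniformly on $\{p\cdot\zeta>0\}$. In the same way, $\eta_j\to-e_r(\beta)$ on $\{p\cdot\zeta<0\}$. These vectors differ, because $0<\beta-\alpha<2\pi$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{Tmain}}]
Lemmas \ref{LBrakke} and \ref{Ldich} give (i).

If $s$ is good and $(z,t)\in S^s$, then $I^s(z,t)$ contains a multiple of $\pi$. Hence
\[
S^s\subset\bigcup_{q\in\{0,\pi\}}\{(z,t)\mid u(z,0,q,t)\in s+2\pi\Z\}.
\]
The two functions on the right are bounded and Lipschitz on the $(n-1)$-dimensional manifold $\Sigma\times[0,T]$. The coarea formula gives (ii).

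For (iii), fix $t>0$ and put $U_q=u(\cdot,0,q,t)$ for rational $q$. There is a set $\Sigma'\subset\Sigma$ of full measure on which every $U_q$ is differentiable, and on which $U_q(z)=U_{q'}(z)$ implies $\nabla U_q(z)=\nabla U_{q'}(z)$. Let $Z_q=(\Sigma\setminus\Sigma')\cup\{\nabla U_q=0\}$. For good $s$, Lemmas \ref{Ldich} and \ref{Ljump} show that
\[
S^s_t\subset\bigcup_{q\in\mathbb Q}Z_q\cap\{U_q=s\}.
\]
By the coarea formula,
\[
\int_\R\cH^{n-3}\big(Z_q\cap\{U_q=s\}\big)\,ds=\int_{Z_q}|\nabla U_q|\,d\cH^{n-2}=0.
\]
So for each $t$ we have $\cH^{n-3}(S^s_t)=0$ for almost every $s$. For good $s$, the sets $S^s_t$ are the compact sections of the closed set $\{(z,s,t)\mid|I^s(z,t)|\ge\pi\}$. Their measure is therefore a measurable function of $(s,t)$, and Fubini's theorem gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{Cgen}}]
Put the hypersurface in a fan, and let the leaves flow classically for a short time. Then apply Lemma \ref{Lfan} and Theorem \ref{Tmain}. For almost every small $s$, the classical flow followed by $\mu^s_t$ has the stated properties. It is smooth at the time where the two parts are joined, by Theorem \ref{Tcons}, which is proved below. For $n=3$, statement (iii) says that $S^s_t$ is empty for almost every $t$. The remaining times form a closed set because $\Sigma$ is compact.
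\end{proof}

\section{Comparison and consistency with smooth solutions}\label{S5}

In this section $n\ge2$ is arbitrary unless stated otherwise. We first compare a solution with a weak set flow that is classical near $\Sigma$. The barrier is a damped distance function, as in \cite{ES1} and \cite[Section 4]{BGM}, placed on the cover.

\begin{lemma}\label{Lavoid}
Let $u$ be a continuous viscosity solution of \eqref{Elev}, lifted to $\tN$. Let $K\subset\tN\times[t_1,t_2]$ be a weak set flow on which $u$ is bounded above. Suppose that over some tube $\{r\le r_1\}$ we have $K=\{\theta\le\gamma(z,r,t)\}$, where $\theta=\gamma$ describes a $C^{2,1}$ mean curvature flow $\Gamma_t$ with boundary $\Sigma$. Then $m(t)=\max_{K_t}u(\cdot,t)$ is nonincreasing.
\end{lemma}

\begin{proof}
It is enough to show that $m(t)\le m(t_1)$. Otherwise there are a number $a>m(t_1)$ and a first time $t_0>t_1$ at which $\{u\ge a\}$ meets $K$; note that their intersection is compact. By (A2), they meet at time $t_0$ only on $\partial\tN$. We may take $r_1$ as small as we like. By compactness, there is $a'\in(m(t_1),a)$ such that $K'=\{u\ge a'\}$ does not meet $K$ on $\{r=r_1,\ t\le t_0\}$.

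On $\{r\le r_1\}$ define the continuous function
\[
\Phi=\begin{cases}
0&\text{if }\theta\ge\gamma,\\
\dist(x,\Gamma_t)&\text{if }\gamma-\frac34\pi\le\theta\le\gamma,\\
r&\text{if }\theta\le\gamma-\frac34\pi.
\end{cases}
\]
It is positive exactly where $r>0$ and $\theta<\gamma$. We claim that at each such point it is touched from below by a $C^{2,1}$ function $d$ with
\begin{equation}\label{Ed}
|\nabla d|=1,\qquad d_t-\Delta_1d\le Cd\quad\text{at that point}.
\end{equation}
Suppose first that the point is in the middle region, and that the segment to its nearest point on $\Gamma_t$ is normal to $\Gamma_t$. We take for $d$ the signed distance to a $C^{2,1}$ extension of $\Gamma_t$ across $\Sigma$. Since $V=H$ at the nearest point,
\[
d_t-\Delta_1d=\sum_i\frac{\kappa_i^2\,d}{1-\kappa_id}\le Cd,
\]
where $\kappa_i$ are the principal curvatures there. In every other case $\Phi=r$ nearby. Then we take $d=r$, for which $\Delta_1r=r^{-1}+O(1)>0$. This proves the claim.

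Take $\lambda>C$. The function $e^{-\lambda t}\Phi$ vanishes on $K'\cap\{t\le t_0\}$ at $r=0$, at $r=r_1$ and at $t=t_1$. By (A1) and \eqref{Ed}, it has no positive maximum on $K'\cap\{r\le r_1,\ t\le t_0\}$. So $\Phi=0$ on this set. But $u\ge a>a'$ at the contact point, so $K'$ contains a neighborhood of it in $\tN$ at time $t_0$. This neighborhood contains points with $r>0$ and $\theta<\gamma$, a contradiction.
\end{proof}

\begin{prop}[Comparison principle]\label{Pcomp}
Let $u$ and $v$ be Dirichlet solutions that lift to the same cover $\tN$. For every $\xi\in\R$ the function
\[
w(t,\xi)=\max_{x\in\tN}\ \min\big(u(x,t)-\xi,\ \xi-v(x,t)\big)
\]
is nonincreasing in $t$. Consequently, $\max(u-v)(\cdot,t)$ is nonincreasing. Also, if $\{u\ge a\}$ and $\{v\le b\}$ are disjoint at $t=0$, then they are disjoint at all times.
\end{prop}

\begin{proof}
The maximum exists, because $u$ is proper on $\tN$ and $u-v$ is bounded. The function $w$ is Lipschitz in $(t,\xi)$. Set
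\[
a(t,\xi)=\xi+w(t,\xi),\qquad b(t,\xi)=\xi-w(t,\xi).
\]
Then $a_\xi+b_\xi=2$ almost everywhere. A Lipschitz function of one variable has zero derivative almost everywhere on the preimage of a null set. So \eqref{Ebc} implies the following, for almost every $t_0$ and then almost every $\xi$. At time $t_0$, either the level $a(t_0,\xi)$ of $u$ or the level $b(t_0,\xi)$ of $v$ is classical along all of $\Sigma$.

Suppose that this holds for the level $b=b(t_0,\xi)$ of $v$. Then Lemma \ref{Lavoid} applies to $K=\{v\le b\}$ on an interval $[t_0-\tau,t_0]$. By the definition of $w$, we have $m(t_0)\ge a(t_0,\xi)$. Hence $m(t)\ge a(t_0,\xi)$ on the whole interval. This means that
\[
w(t,\xi)\ge w(t_0,\xi)\qquad\text{for }t_0-\tau\le t\le t_0.
\]
The other case gives the same conclusion, after replacing $(u,v,\theta)$ by $(-v,-u,-\theta)$. Thus $w_t\le0$ almost everywhere. Since $w$ is Lipschitz, it is nonincreasing in $t$.

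Finally, $\max(u-v)=2\sup_\xi w$. The sets $\{u\ge a\}$ and $\{v\le b\}$ are disjoint at time $t$ exactly when $w(t,\frac{a+b}2)<\frac{a-b}2$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{Twp}}]
The solution in Theorem \ref{Tmain} satisfies \eqref{Ebc}, by (ii) if $n=2$ and by (iii) if $n=3$. Uniqueness and the contraction property follow from Proposition \ref{Pcomp}.

Suppose now that the zero sets of two Dirichlet solutions $u$ and $v$ at $t=0$ are the same hypersurface, and that both functions cross zero there in the same direction. Off this hypersurface we regard both as functions with values in $(0,2\pi)$. Their difference extends continuously by zero. So they lift to the same cover, and the lifts have the same sign at $t=0$. Apply Proposition \ref{Pcomp} with $(a,b)=(\delta,0)$ and $(0,-\delta)$ for all $\delta>0$, and again with $u$ and $v$ exchanged. It follows that the lifts have the same sign at all times. Hence their zero sets agree.
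\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{Tcons}}]
The lift of $\Gamma_t$ divides $\tN$ into two closed regions, which start as $\{u_0\le s\}$ and $\{u_0\ge s\}$. Both are weak set flows. By Lemma \ref{Lavoid} and its mirror image, $u\le s$ on the first and $u\ge s$ on the second. Thus $\Gamma_t\subset\Gamma^s_t$.

For small $\delta>0$, the classical solutions starting from $\Gamma_0^{s\pm\delta}$ also exist and are embedded on $[0,T]$, and they converge to $\Gamma_t$ as $\delta\to0$. By the same argument, $\{u=s\}$ lies between their lifts. Hence $\Gamma^s_t\subset\Gamma_t$.
\end{proof}

For $n\le3$, these two proofs show that the evolution of a general $\Gamma_0$ depends neither on the fan nor on the short time used before applying Lemma \ref{Lfan}.

\begin{exam}\label{Xsharp}
We show that (ii) of Theorem \ref{Tmain} is sharp, using the kind of collision pictured in \cite{BGM}. Take a planar arc from $p$ to $q$ which is embedded, except that an interior strand passes through $p$, transversally to the initial direction of the arc. If $n\ge3$, place the arc in an open half-plane and rotate it about the edge. Then $\Sigma$ consists of two spheres of dimension $n-2$. Bend the strand so that the mean curvature vector at $p$ is nonzero and points to the side on which the arc leaves $p$. Under the immersed classical flow, the strand immediately moves to that side.

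Now push the strand slightly to the other side, so that the hypersurface is embedded. Put it in a rotationally symmetric fan $\Gamma^s_0$. By continuous dependence, for all small $|s|$ the classical flow stops being embedded at a time $t(s)$ at which it is still a smooth immersion. The strong maximum principle excludes a first contact between interior points. So an interior sheet reaches $\Sigma$ at time $t(s)$, and by symmetry it does so along a whole component. Let $u$ be given by Lemma \ref{Lfan} and Theorem \ref{Tmain}, starting from an earlier time. By Theorem \ref{Tcons}, the level $s$ has two sheets near this component just before $t(s)$. It is therefore not classical there at time $t(s)$. Hence $\cH^{n-2}(S^s)>0$ for all small $|s|$.
\end{exam}

\section{Some open questions}\label{S6}

\subsection{Uniqueness in higher dimensions}
Proposition \ref{Pcomp} holds for every $n$. For $n\ge4$, however, we do not know whether the solution in Theorem \ref{Tmain} satisfies \eqref{Ebc}, or whether it is independent of the sequence $\eps\to0$. Both would follow from a Sard theorem for the heights of the arcs on which the trace of $u$ is constant. Lemma \ref{Ljump} is the first-order step of such a theorem.

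\subsection{Driving force}
The model for spirals in \cite{FIM,O} is $V=H+\mathrm{const}$. Theorem \ref{Twp} covers curves pinned at points, but only with zero driving force. An extension along the present lines would need forced versions of (B1)--(B4).

\subsection{Non-orientable hypersurfaces}
A non-orientable hypersurface is not a regular level set of a circle-valued function, and its boundary tangent flows need not be flat \cite{W4}. We do not know whether Corollary \ref{Cgen} holds in that case.

\begin{thebibliography}{CCMS}

\bibitem[BGM]{BGM}
X.~Bian, Y.~Giga and H.~Mitake,
A level-set method for a mean curvature flow with a prescribed boundary.
arXiv:2306.14218.

\bibitem[CGG]{CGG}
Y.-G.~Chen, Y.~Giga and S.~Goto,
Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations.
\emph{J.\ Differential Geom.}\ 33 (1991), 749--786.

\bibitem[CCMS]{CCMS}
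O.~Chodosh, K.~Choi, C.~Mantoulidis and F.~Schulze,
Mean curvature flow with generic initial data.
\emph{Invent.\ Math.}\ 237 (2024), 121--220.

\bibitem[EH]{EH}
K.~Ecker and G.~Huisken,
Interior estimates for hypersurfaces moving by mean curvature.
\emph{Invent.\ Math.}\ 105 (1991), 547--569.

\bibitem[ES1]{ES1}
L.~C.~Evans and J.~Spruck,
Motion of level sets by mean curvature.\ I.
\emph{J.\ Differential Geom.}\ 33 (1991), 635--681.

\bibitem[ES4]{ES4}
L.~C.~Evans and J.~Spruck,
Motion of level sets by mean curvature.\ IV.
\emph{J.\ Geom.\ Anal.}\ 5 (1995), 77--114.

\bibitem[FIM]{FIM}
N.~Forcadel, C.~Imbert and R.~Monneau,
Uniqueness and existence of spirals moving by forced mean curvature motion.
\emph{Interfaces Free Bound.}\ 14 (2012), 365--400.

\bibitem[Ga]{Ga}
C.~Gasparetto,
Epsilon-regularity for the Brakke flow with boundary.
arXiv:2206.08830.

\bibitem[G]{G}
Y.~Giga,
Surface Evolution Equations. A Level Set Approach.
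\emph{Birkh\"auser, Basel,} 2006.

\bibitem[HS]{HS}
R.~Hardt and L.~Simon,
Boundary regularity and embedded solutions for the oriented Plateau problem.
\emph{Ann.\ of Math.}\ 110 (1979), 439--486.

\bibitem[I]{I}
T.~Ilmanen,
Elliptic regularization and partial regularity for motion by mean curvature.
\emph{Mem.\ Amer.\ Math.\ Soc.}\ 108 (1994), no.~520.

\bibitem[LT]{LT}
T.~Laux and K.~Takasao,
Generic mean curvature flow with obstacles.
arXiv:2507.06150.

\bibitem[O]{O}
T.~Ohtsuka,
A level set method for spiral crystal growth.
\emph{Adv.\ Math.\ Sci.\ Appl.}\ 13 (2003), 225--248.

\bibitem[SZ]{SZ}
P.~Sternberg and W.~P.~Ziemer,
Generalized motion by curvature with a Dirichlet condition.
\emph{J.\ Differential Equations} 114 (1994), 580--600.

\bibitem[St]{St}
A.~Stone,
A boundary regularity theorem for mean curvature flow.
\emph{J.\ Differential Geom.}\ 44 (1996), 371--434.

\bibitem[ST]{ST}
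S.~Stuvard and Y.~Tonegawa,
An existence theorem for Brakke flow with fixed boundary conditions.
arXiv:1912.02404.

\bibitem[W1]{W1}
B.~White,
The topology of hypersurfaces moving by mean curvature.
\emph{Comm.\ Anal.\ Geom.}\ 3 (1995), 317--333.

\bibitem[W2]{W2}
B.~White,
A local regularity theorem for mean curvature flow.
\emph{Ann.\ of Math.}\ 161 (2005), 1487--1519.

\bibitem[W3]{W3}
B.~White,
Mean curvature flow with boundary.
\emph{Ars Inven.\ Anal.}\ (2021), Paper No.~4, 43 pp.

\bibitem[W4]{W4}
B.~White,
Boundary singularities in mean curvature flow and total curvature of minimal surface boundaries.
\emph{Comment.\ Math.\ Helv.}\ 97 (2022), 669--689.

\end{thebibliography}
\end{document}
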